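\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\bt}{\bar\tau}
\newcommand{\cE}{\mathsf{E}}
\newcommand{\cA}{\mathsf{A}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title[Countable Lebesgue spectrum for the BCZ map and its lifts]{Countable Lebesgue spectrum for the BCZ map and its lifts to covers of $\SL(2,\R)/\SL(2,\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

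\begin{document}

\begin{abstract}
We prove that the BCZ map has countable Lebesgue spectrum. This strengthens the weak mixing theorem of Cheung and Quas and the mixing theorem of Artiles, Best, and Bordignon. The same holds for the lift of the map to every finite cover of $\SL(2,\R)/\SL(2,\Z)$, and for the return maps constructed by Heersink to study Farey fractions in congruence classes. As an application, we show that the limiting autocovariances of bounded continuous functions of the gaps between these fractions come from a spectral density.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

Boca, Cobeli, and Zaharescu \cite{BCZ} observed that the denominators of consecutive Farey fractions are generated by an area-preserving map of a triangle, now called the BCZ map. Its ergodic properties were the subject of questions raised in \cite{BZ}. Athreya and Cheung \cite{AC} identified the map as a first return map of the horocycle flow on $\SL(2,\R)/\SL(2,\Z)$, deduced that it is ergodic with zero entropy, and asked whether it is mixing. Cheung and Quas \cite{CQ} proved weak mixing, Artiles \cite{Ar} extended their result to lattice surfaces, and recently Artiles, Best, and Bordignon \cite{ABB} proved that the BCZ map is mixing. In a different direction, Heersink \cite{He} used a method of Fisher and Schmidt \cite{FS} to lift the section of \cite{AC} to finite covers. There an arithmetic condition on a fraction becomes a choice of sheets, and its statistics follow from equidistribution in the cover.

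In this paper, we determine the spectrum of the BCZ map and of its lifts. We use an arithmetic condition that is already present in the BCZ map, namely that the lattice vectors which produce returns are primitive. Divisibility by the primes up to a given bound can be read from the sheet of a finite cover, much like the congruence conditions in \cite{He}. Equidistribution among the sheets then makes the large primes act independently on the number of returns.

Recall that the BCZ map is defined on $\Omega=\{(a,b)\in(0,1]^2:a+b>1\}$ by
\[(a,b)\mapsto\left(b,\left\lfloor\frac{1+a}{b}\right\rfloor b-a\right).\]
An invertible transformation $T$ preserving a probability measure has \textit{countable Lebesgue spectrum} if the operator $Uf=f\circ T$, restricted to the space $L^2_0$ of functions with integral zero, is unitarily equivalent to a sum of countably infinitely many copies of the shift on $\ell^2(\Z)$. Let $G=\SL(2,\R)$ and $\Gamma=\SL(2,\Z)$, and let $\Gamma(n)$ be the principal congruence subgroup of level $n$. For a finite index subgroup $H\subseteq\Gamma$ and a set of sheets $M\subseteq\Gamma/H$, let $r_M$ be the first return map of the horocycle flow on $G/H$ to the section $\Omega_M$ of \cite{He}, which we describe in Section \ref{sec:2}. Our main result is the following:

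\begin{theorem}\label{T1}
Let $H$ be a finite index subgroup of $\Gamma$. Let $M\subseteq\Gamma/H$ be nonempty and closed under left multiplication by $\sm1{-1}01$ and by $\Gamma(n_0)$ for some $n_0\geq1$. Then $r_M$ has countable Lebesgue spectrum.
\end{theorem}

The condition involving $\Gamma(n_0)$ is automatic if $H$ is a congruence subgroup. It also holds for every $H$ if $M=\Gamma/H$. Taking $H=\Gamma$, we obtain:

\begin{corollary}\label{C1}
The BCZ map has countable Lebesgue spectrum.
\end{corollary}

Mixing is the assertion that the Fourier coefficients of the spectral measures on $L^2_0$ tend to zero. It therefore follows from Corollary \ref{C1} by the Riemann--Lebesgue lemma, and our proof does not use the theorems of \cite{CQ} or \cite{ABB}. To our knowledge, it was not known whether the spectrum of the BCZ map has any absolutely continuous part.

The horocycle flow has countable Lebesgue spectrum \cite{Pa}, but this does not pass to return maps. Indeed, the flow is loosely Bernoulli \cite{Ra1}, so it also has measurable sections whose return maps are irrational rotations. For smooth time changes of horocycle flows on compact surfaces, absolute continuity was proved by Forni and Ulcigrai \cite{FU} and by Tiedra de Aldecoa \cite{Ti}, and countable multiplicity by Fayad, Forni, and Kanigowski \cite{FFK}. Those proofs differentiate the time change, which has no counterpart for the integer-valued count of returns. De la Rue \cite{dlR} showed that every ergodic transformation induces one with Lebesgue spectrum on some set, and Abdedou, Fayad, and Thouvenot \cite{AFT} obtained infinite multiplicity. In these works the set is constructed for the purpose, whereas our section is given in advance.

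For a subinterval $I\subseteq[0,1]$, let $\gamma_0<\cdots<\gamma_{N(Q)}$ be the Farey fractions of order $Q$ in $I$ that are selected by $M$ as in \cite[Theorem 1]{He}. For example, these may be all the fractions, or those whose numerator and denominator lie in given congruence classes. Put $d_i=Q^2(\gamma_{i+1}-\gamma_i)$. By \cite[Sections 5.4 and 6]{He}, any fixed number of consecutive $d_i$ are jointly distributed, as $Q\to\infty$, like the consecutive return times to $\Omega_M$. Theorem \ref{T1} thus gives the following:

\begin{corollary}\label{C2}
Let $H$ and $M$ be as in Theorem \ref{T1}, let $\varphi$ be a bounded continuous function on $[0,\infty)$, and let $\varphi_0$ be the limiting average of $\varphi(d_i)$. There is a nonnegative $S\in L^1[0,1]$ such that for every integer $h\geq0$,
\[\lim_{Q\to\infty}\frac1{N(Q)}\sum_{0\leq i<N(Q)-h}\varphi(d_{i+h})\overline{\varphi(d_i)}=|\varphi_0|^2+\int_0^1e^{2\pi ih\theta}S(\theta)\,d\theta.\]
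\end{corollary}

As in \cite{CQ} and \cite{ABB}, we perturb a point of the section and count the returns that are lost. This is a discrete form of the shearing argument of Marcus \cite{Ma}. Those two papers perturb by the diagonal group, and we use the opposite horocycle group instead. A perturbation of size $K^{-2}$ in this direction hardly affects the first $K$ returns, yet it removes about $(N/K)^2$ of the first $N$. Cutting a trigonometric polynomial of degree $N$ into pieces of length $K$ costs a factor $(N/K)^{1/2}$, while averaging over the number of lost returns gains about $N/K$ at a typical frequency. A sieve argument is needed to show that a spectral measure is not concentrated on the atypical frequencies.

In Section \ref{sec:2}, we review the sections $\Omega_M$ and describe the effect of a perturbation. In Section \ref{sec:3}, we prove a rate in the ergodic theorem. The lost returns are primitive lattice points in a thin triangle, and we study their number in Section \ref{sec:4}. In Section \ref{sec:5}, we construct a partition on which the first $K$ returns are stable. We combine these results in Section \ref{sec:6} to bound the dyadic pieces of a spectral measure, and we deduce absolute continuity in Section \ref{sec:7}. Finally, in Section \ref{sec:8}, we compute the multiplicity and complete the proof of Theorem \ref{T1}.

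\section{The BCZ map and the lifted Poincar\'e sections}\label{sec:2}

From now on, $H$, $M$, and $n_0$ are as in Theorem \ref{T1}. Constants, including those implied by $\ll$, depend only on these data unless we indicate otherwise. The letter $c$ denotes a positive constant that may change from line to line. We write $\TT=\R/\Z$ and $e(\theta)=e^{2\pi i\theta}$, and $\|\theta\|$ is the distance from $\theta$ to $\Z$.

\subsection{The section $\Omega_M$}

Let
\[p_{a,b}=\begin{pmatrix}a&b\\0&a^{-1}\end{pmatrix},\qquad h_\tau=\begin{pmatrix}1&0\\-\tau&1\end{pmatrix},\qquad u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\]
and let $\Omega_M=\{p_{a,b}gH:(a,b)\in\Omega,\ gH\in M\}$. Let $\mu$ be the probability measure on $\Omega_M$ proportional to $da\,db$ times counting measure on $M$. We use the following facts from \cite{AC} and \cite[Section 4]{He}. The set $\Omega_M$ is a Poincar\'e section for the ergodic flow $h_\tau$ on $G/H$. The return times are at least $1$, and their mean is $\bt=\pi^2[\Gamma:H]/(3\,\#M)$. In the coordinates $h_\tau x$, the Haar probability measure is $\bt^{-1}d\mu\,d\tau$. Hence the return map $T=r_M$ is invertible and ergodic for $\mu$. For $H=\Gamma$ it is the BCZ map.

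It is convenient to put $P(\alpha,\beta)=p_{1/\beta,\alpha/\beta}$. Since $P(\alpha+1,\beta)=P(\alpha,\beta)u_1$ and $u_1M=M$, each point of $\Omega_M$ is uniquely of the form
\[x=P(\alpha,\beta)gH,\qquad 0\leq\alpha<1,\quad\beta\geq1,\quad gH\in M,\]
and $d\mu=2(\#M)^{-1}\beta^{-3}\,d\alpha\,d\beta$ on each sheet. We have $u_sP(\alpha,\beta)=P(\alpha+s\beta^2,\beta)$. So $u_s$ preserves $\Omega_M$ and $\mu$, and its orbits in $\Omega_M$ are closed. We let $\tau_j(x)$ be the time of the $j$th return of $x$, with $\tau_0=0$, and $\beta_j(x)$ the $\beta$-coordinate of $T^jx$.

For $v=(v_1,v_2)\in\Z^2$, let $\ell_\alpha(v)=v_1+\alpha v_2$, so that $P(\alpha,\beta)v=(\ell_\alpha(v)/\beta,\beta v_2)$. Define
\[\mathcal V_g=\{\gamma e_1:\gamma\in\Gamma,\ \gamma^{-1}gH\in M\},\qquad\Lambda_x=P(\alpha,\beta)\mathcal V_g,\]
where $e_1=(1,0)$. Then $\Lambda_{u_sx}=u_s\Lambda_x$. We have $h_\tau x\in\Omega_M$ exactly when $h_\tau P(\alpha,\beta)\gamma=P(\alpha',\beta')$ with $\beta'\geq1$ and $\gamma^{-1}gH\in M$. So the returns of $x$ correspond to the points $(X,Y)\in\Lambda_x$ with $0<X\leq1$ and $Y>0$, through $\tau_j=Y/X$ and $\beta_j=1/X$.

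If $\gamma e_1\equiv\gamma'e_1\bmod n_0$, then $\gamma'^{-1}\gamma$ lies in the group generated by $u_1$ and $\Gamma(n_0)$, which preserves $M$. Hence $\mathcal V_g$ is the set of all primitive vectors in a nonempty set $\mathcal C_g$ of classes modulo $n_0$, each of which contains primitive vectors. No vector in these classes is divisible by a prime factor of $n_0$.

We will often use the following first moment identity. For $v_2\neq0$ and any interval $J$,
\begin{equation}\label{e21}
\int_0^1\#\{v_1\in\Z:\ell_\alpha(v)\in J\}\,d\alpha=|J|.
\end{equation}

\subsection{Perturbing a point of the section}

Let $y=p_{z,s}$ with $z\geq1$ and $s\geq0$. For $\tau\geq0$, matrix multiplication gives
\begin{equation}\label{e22}
h_{\tau'}y=y_\tau h_\tau,\qquad\text{where}\quad y_\tau=p_{z+s\tau,s},\quad\tau'=\frac{\tau}{z(z+s\tau)}.
\end{equation}

\begin{lemma}\label{L1}
Suppose that $x,yx\in\Omega_M$. The returns of $yx$ up to time $\tau'$ are, in the same order, the points $y_{\tau_j}T^jx$ for which $0<\tau_j\leq\tau$ and $\beta_j\geq z+s\tau_j$.
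\end{lemma}

\begin{proof}
The map $\tau\mapsto\tau'$ is increasing. Multiplication by $y_\tau$ divides $\beta$ by $z+s\tau\geq1$, so $y_\tau^{-1}\Omega_M$ is the part of $\Omega_M$ where $\beta\geq z+s\tau$. Now apply \eqref{e22}.
\end{proof}

We say that the index $j$ is \textit{lost} if $\beta_j<z+s\tau_j$.

For an integer $\lambda\geq1$, a \textit{cell} is a subset of one sheet of the form
\[\frac i\lambda\leq\alpha<\frac{i+1}\lambda,\qquad\frac j\lambda<\frac1\beta\leq\frac{j+1}\lambda\qquad(0\leq i,j<\lambda).\]
Each cell has measure at most $2\lambda^{-2}$. A \textit{$\lambda$-step function} is a function $f$ with $|f|\leq1$ that is constant on each cell. Let $\mathcal B_\epsilon$ be the set of $x$ that are moved out of their cell, possibly out of $\Omega_M$, by some $p_{z,s}$ with $1\leq z\leq1+\epsilon$ and $0\leq s\leq\epsilon$. Such a matrix changes $1/\beta$ by at most $\epsilon$ and $\alpha$ by at most $\epsilon\beta^2$. Therefore
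\begin{equation}\label{e23}
\mu(\mathcal B_\epsilon)\ll\min(1,\lambda\epsilon)+\int_1^\infty\min(1,\lambda\epsilon\beta^2)\frac{d\beta}{\beta^3}\ll(\lambda\epsilon)^{1/2}.
\end{equation}

\section{A rate in the ergodic theorem}\label{sec:3}

We use Ratner's theorem on the rate of mixing \cite{Ra2} in the following form. If $F$ is a smooth function on $G/H$ with integral zero and $\Theta$ is the generator of $\mathrm{SO}(2)$, then
\begin{equation}\label{e31}
|\langle F\circ h_\tau,F\rangle|\ll(1+|\tau|)^{-c}\sum_{k=0}^3\|\Theta^kF\|_2^2.
\end{equation}
For integers $W\geq1$ and $d$, define
\[\Err_f(W,d)=\int\bigg|\frac1W\sum_{n=0}^{W-1}f(T^{n+d}x)\overline{f(T^nx)}-\langle U^df,f\rangle\bigg|\,d\mu(x).\]

\begin{lemma}\label{L2}
There is $c_1\in(0,\frac12]$ such that for every $\lambda$-step function $f$,
\[\Err_f(W,d)\ll\lambda(1+|d|)W^{-c_1},\qquad\text{and}\qquad\mu\{|\tau_n-\bt n|>n^{1-c_1}\}\ll n^{-c_1}.\]
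\end{lemma}

\begin{proof}
We may assume that $d\geq0$. Put $\varphi=(f\circ T^d)\bar f$ and $\lambda'=\lambda(1+d)$, and let $0<\epsilon<1$. Suppose that $\tau_d(x)\leq\epsilon^{-1/2}$ and $T^jx\notin\mathcal B_{2\sqrt\epsilon}$ for $0\leq j\leq d$. By Lemma \ref{L1}, we then have $yx\in\Omega_M$ and $\varphi(yx)=\varphi(x)$ for all $y=p_{z,s}$ with $1\leq z\leq1+\epsilon$ and $0\leq s\leq\epsilon$. By Markov's inequality and \eqref{e23}, the excluded set has measure $\ll\lambda'\epsilon^{1/4}$.

Define $F$ on $G/H$ by $F(h_{-\tau}x)=\varphi(x)$ for $x\in\Omega_M$ and $0\leq\tau<1$, and $F=0$ elsewhere. Equation \eqref{e22} reads $yh_{-\tau}=h_{-\tau'}y_\tau$ with $0\leq\tau'\leq\tau$. Since $y$ preserves Haar measure, it follows that
\[\|F\circ y-F\|_1\ll\lambda'\epsilon^{1/4}\]
for $y=u_\epsilon$ and $y=p_{1+\epsilon,0}$. This bound is clear for $y=h_\epsilon$, and hence it holds for all $y\in G$ within $\epsilon$ of the identity. Convolving $F$ with a bump function at scale $\epsilon$ changes it by $O(\lambda'\epsilon^{1/4})$ in $L^1$ and makes its first three derivatives $O(\epsilon^{-3})$. We apply \eqref{e31} to the smoothed function minus its integral, and take for $\epsilon$ a small negative power of $R$. This gives
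\[\bigg\|\frac1R\int_0^RF\circ h_\tau\,d\tau-\int F\bigg\|_1\ll\lambda'R^{-c}\qquad(R\geq1).\]
Restricting to the points $h_{-\tau}x$ with $0\leq\tau<1$, we obtain
\[\int\bigg|\sum_{j\geq0:\,\tau_j<R}\varphi(T^jx)-\frac R\bt\int\varphi\,d\mu\bigg|\,d\mu\ll\lambda'R^{1-c}.\]
The case $\varphi=1$ and Markov's inequality give the second assertion. Taking $R=\bt W$ and using the case $\varphi=1$ to control the number of terms gives the first.
\end{proof}

Put $\kappa=c_1/2000$. We call a $\lambda$-step function $f$ \textit{$N_*$-regular} if $\lambda\leq N_*^{4/5}$ and
\begin{equation}\label{e32}
\Err_f(W,d)\leq W^{-\kappa}\qquad\text{whenever }W\geq N_*^{1/2}\text{ and }|d|\leq W^\kappa.
\end{equation}
By Lemma \ref{L2}, every step function is $N_*$-regular for all large $N_*$.

\section{Primitive lattice points in a thin triangle}\label{sec:4}

Throughout this section, $R,s>0$ and $sR\leq1$. Define
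\[\Delta(R,s)=\{(X,Y):0<Y\leq R,\ X\leq1<X+sY\},\qquad Z_x(R,s)=\#(\Lambda_x\cap\Delta(R,s)).\]
The triangle $\Delta(R,s)$ has area $A=sR^2/2$, and we assume that $A\geq1$. We will see that $Z_x(R,s)$ is essentially the number of returns before time $R$ that are lost when $x$ is replaced by $u_sx$.

Let $S_x$ be the set of all $v\in\Z^2$ whose class lies in $\mathcal C_g$ and for which $P(\alpha,\beta)v\in\Delta(R,s)$. The geometric condition is
\begin{equation}\label{e41}
0<v_2\leq R/\beta,\qquad0\leq\beta-\ell_\alpha(v)<s\beta^2v_2.
\end{equation}
For $\eta\in\Z^2$ and $Q\geq1$, let $S_x(\eta,Q)$ be the set of $v\in S_x$ such that $v+\eta$ is not divisible by any prime $p\leq Q$ with $p\nmid n_0$. By \eqref{e21} and \eqref{e41}, the mean number of $v\in S_x$ divisible by $p$ is at most $2A/p^2$. Hence $Z_x(R,s)\leq\#S_x(0,Q)$ and
\begin{equation}\label{e42}
\int\big(\#S_x(0,Q)-Z_x(R,s)\big)\,d\mu\ll A/Q.
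\end{equation}

\subsection{The size of $Z_x$}

Put $\epsilon=A^{-19/20}$. We call $x$ \textit{balanced} if $P(\alpha,\beta)\Z^2$ has no nonzero vector with $|X|\leq\epsilon sR$ and $|Y|\leq\epsilon R$. By \eqref{e21}, such a vector with $v_2\neq0$ exists with probability at most $4\epsilon^2A$. One with $v_2=0$ requires $\beta\geq1/\epsilon$. So
\begin{equation}\label{e43}
\mu\{x\text{ is not balanced}\}\ll A^{-9/10}.
\end{equation}

Suppose that $x$ is balanced, and divide $X$ by $sR$ and $Y$ by $R$. The triangle becomes half of a unit square. The lattice has covolume $1/(2A)$, and its nonzero vectors have sup norm greater than $\epsilon$. This has two consequences. First, the elements of $S_x$ are distinct modulo every prime $p\geq A^{19/20}$. Second, counting along lines parallel to a shortest vector shows that each coset of $k\Z^2$ has
\[A/k^2+O(1+A^{19/20}/k)\]
elements satisfying \eqref{e41}. Put $Q_0=A^{24/25}$ and $\varrho=\#\mathcal C_g/n_0^2$. Taking $k=n_0$ and $k=pn_0$, we find that
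\[\#S_x(\eta,Q_0)\geq\varrho A\Big(1-\sum_pp^{-2}\Big)-O(Q_0+A^{19/20}\log A).\]
Since $\sum_pp^{-2}<\frac12$, for large $A$, balanced $x$, and every $\eta$ we have
\begin{equation}\label{e44}
\frac A{2n_0^2}\leq\#S_x(\eta,Q_0)\leq\#S_x\leq2A.
\end{equation}

The next lemma is a variant of the random Minkowski theorem of Athreya and Margulis \cite{AM}; compare also \cite[Theorem 1.2]{ABB}.

\begin{lemma}\label{L3}
We have $\mu\{Z_x(R,s)=0\}+\mu\{Z_x(R,s)>2A\}\ll A^{-9/10}$.
\end{lemma}

\begin{proof}
We may assume that $A$ is large and, by \eqref{e43}, that $x$ is balanced. Then $Z_x\leq2A$. If $Z_x=0$, the integrand in \eqref{e42} with $Q=Q_0$ is at least $A/(2n_0^2)$. This has probability $\ll1/Q_0$.
\end{proof}

\subsection{Equidistribution among the sheets}

Let $q$ be $n_0$ times the product of the primes $p\leq Q$ with $p\nmid n_0$. The pairs $(x,\eta\bmod q)$ form the lift of $\Omega_M$ to a finite cover of $G/H$, in which a $q$-torsion point of the lattice is marked. The class of $\eta$ labels the sheet, and $\#S_x(\eta,Q)$ is a function on this lift. Its distribution on the sheet $\eta=0$ is what we need, but its average over the sheets is what we can compute. The following lemma shows that the two agree in the limit.

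\begin{lemma}\label{L4}
Fix $A_0$, $Q$, and $\eta\in n_0\Z^2$. As $R\to\infty$, uniformly for $1\leq A\leq A_0$ and $\theta\in\TT$,
\[\int e(\theta\,\#S_x(\eta,Q))\,d\mu-\int e(\theta\,\#S_x(0,Q))\,d\mu\to0.\]
\end{lemma}

\begin{proof}
Fix $B>1$ and $0<\epsilon<1$. For irrational $\alpha$, the set $\ell_\alpha(\eta+q\Z^2)$ is dense in $\R$. So on a set of $\alpha$ of measure at least $1-\epsilon$ we can choose $\eta'=\eta'(\alpha)\in\eta+q\Z^2$, measurably and from a finite set, with $0\leq\ell_\alpha(\eta')\leq\epsilon$. Let $W_0\geq1$ bound all the $|\eta_2'|$. For such $\alpha$ and for $\beta\leq B$, put
\[\beta'=\beta+\ell_\alpha(\eta'),\qquad x'=P(\alpha,\beta')gH.\]
The map $x\mapsto x'$ is injective, preserves $d\alpha\,d\beta$, and changes the density of $\mu$ by a factor $1+O(\epsilon)$. Its domain and its image have measure $1-O(\epsilon+B^{-2})$.

Since $\eta'\in n_0\Z^2$, a vector $v$ with class in $\mathcal C_g$ satisfies $v+\eta'\in S_{x'}$ exactly when
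\begin{equation}\label{e45}
0<v_2+\eta_2'\leq R/\beta',\qquad0\leq\beta-\ell_\alpha(v)<s\beta'^2(v_2+\eta_2').
\end{equation}
Suppose that $R\geq W_0$ and that exactly one of \eqref{e41} and \eqref{e45} holds. There are two possibilities. Either $v_2$ is one of $O(\epsilon R+W_0)$ values and $\beta-\ell_\alpha(v)$ lies in an interval of length $O_B(sR)$, or $v_2$ is one of $O(R)$ values and $\beta-\ell_\alpha(v)$ lies in an interval of length $O_B(s(\epsilon R+W_0))$. These sets of values and intervals can be taken independent of $\alpha$. By \eqref{e21}, the probability that such a $v$ exists with $v_2\neq0$ is $O_B(\epsilon A_0+W_0sR)$. If $v_2=0$, then $\beta$ is within $O_B(sR)$ of an integer. As $sR=2A/R\to0$, we conclude that $S_{x'}=S_x+\eta'$ outside a set of measure $O_B(\epsilon A_0)+o(1)$.

When this equality holds, $\#S_{x'}(0,Q)=\#S_x(\eta',Q)=\#S_x(\eta,Q)$. So the two integrals differ by $O(B^{-2})+O_B(\epsilon A_0)+o(1)$. Let $R\to\infty$, then $\epsilon\to0$, and then $B\to\infty$.
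\end{proof}

\begin{proposition}\label{P1}
Fix $A_0$. As $R\to\infty$, uniformly for $1\leq A\leq A_0$ and $\theta\in\TT$,
\[\bigg|\int e(\theta Z_x(R,s))\,d\mu\bigg|\ll A^{-9/10}+\exp\big(-c\|\theta\|^2A^{1/30}\big)+o(1).\]
The implied constant and $c$ do not depend on $A_0$.
\end{proposition}

\begin{proof}
We may assume that $A$ is large. Take $Q=A_0^2$. By \eqref{e42}, replacing $Z_x$ by $\#S_x(0,Q)$ costs $O(1/A)$. By Lemma \ref{L4}, we may then replace $0$ by a uniformly random $\eta\in n_0\Z^2/q\Z^2$. The residues of $\eta$ modulo the primes $p\leq Q$ with $p\nmid n_0$ are independent and uniform. By \eqref{e43}, it suffices to bound the expectation of $e(\theta\,\#S_x(\eta,Q))$ for a fixed balanced $x$.

Condition on the residues for $p\leq Q_0$, and put $S'=S_x(\eta,Q_0)$. For $Q_0<p\leq Q$, let $\chi_p$ be the number of $v\in S'$ with $p\mid v+\eta$. The elements of $S'$ are distinct modulo $p$. So the $\chi_p$ are independent Bernoulli variables with means $\#S'/p^2\leq\frac12$. We have
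\[\#S_x(\eta,Q)=\#S'-\sum_{Q_0<p\leq Q}\chi_p,\]
unless some $v+\eta$ with $v\in S'$ is divisible by two of these primes. That event has probability $\ll A/Q_0^2\leq A^{-9/10}$. Finally, $|\mathbb E\,e(-\theta\chi_p)|\leq\exp(-c\|\theta\|^2\#S'/p^2)$. By \eqref{e44} and Chebyshev's estimate,
\[\sum_{Q_0<p\leq2Q_0}\frac{\#S'}{p^2}\gg\frac A{Q_0\log A}\gg A^{1/30}.\qedhere\]
\end{proof}

\section{A partition of the orbits of $u_s$}\label{sec:5}

Let $K$ be a large integer and $R_K=2\bt K$. We call $x$ a \textit{cut point} if $P(\alpha,\beta)\Z^2$ meets the segment $\{1\}\times(0,R_K]$. Equivalently, $\alpha=(\beta-v_1)/v_2$ for some $v\in\Z^2$ with $1\leq v_2\leq R_K/\beta$. The cut points divide each orbit of $u_s$ in $\Omega_M$ into finitely many arcs, which we call \textit{atoms}. An orbit with $\beta>R_K$ is a single atom. Let $\omega(x)$ be the length of the atom of $x$ in the parameter $s$. Let $\cE$ be the conditional expectation that averages a function over each atom.

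\begin{lemma}\label{L5}
For $u>0$, we have $\mu\{\omega\leq u/K^2\}\ll u^2+K^{-2}$.
\end{lemma}

\begin{proof}
We may assume that $4\bt^2u<1$, and we discard the set $\beta>R_K$, which has measure $\ll K^{-2}$. An atom with $\omega\leq u/K^2$ is an interval of length at most $\beta^2u/K^2$ in $\alpha$, with endpoints $(\beta-v_1)/v_2$ and $(\beta-v_1')/v_2'$. Thus
\begin{equation}\label{e51}
|\beta(v_2'-v_2)-l|\leq4\bt^2u<1,\qquad\text{where }l=v_1v_2'-v_1'v_2.
\end{equation}
The endpoints are distinct, so this forces $v_2\neq v_2'$.

Let $B\leq\beta\leq2B$, where $B\geq1$ is a power of $2$. Fix $v_2\neq v_2'$, and let $k$ be their greatest common divisor. Then $k\mid l$, and each $l$ arises from $k$ pairs $(v_1,v_1')$ up to translation of $\alpha$ by an integer. There are $O(B|v_2'-v_2|/k)$ possible values of $l$. For each of them, \eqref{e51} confines $\beta$ to an interval of length $O(u/|v_2'-v_2|)$. So the number of short atoms on a sheet, integrated over $\beta\in[B,2B]$, is $\ll(K/B)^2Bu$. We multiply by their length $O(B^2u/K^2)$ and by the density $O(B^{-3})$ to get $O(u^2B^{-2})$, and we sum over $B$.
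\end{proof}

\begin{lemma}\label{L6}
If $f$ is a $\lambda$-step function and $0\leq j<K$, then
\[\|U^jf-\cE U^jf\|_2^2\ll K^{-c}+(\lambda K^{-9/10})^{1/2}.\]
\end{lemma}

\begin{proof}
Write the variance on an atom as an integral over pairs $(x,u_sx)$ with $s>0$. It then suffices to bound the measure of the set of $x$ for which $f(T^ju_sx)\neq f(T^jx)$ for some $s>0$ before the next cut point. Put $s_0=K^{-19/10}$, and suppose that
\[Z_x(R_K,s_0)>0,\qquad\tau_K(x)\leq R_K,\qquad T^jx\notin\mathcal B_{s_0R_K}.\]
By Lemmas \ref{L3} and \ref{L2} and by \eqref{e23}, these conditions fail on a set of acceptable measure. The first condition shows that the next cut point is $u_{s_1}x$ with $s_1<s_0$.

Let $0<s<s_1$. If an index $i\leq K$ were lost for $u_s$, the corresponding point of $\Lambda_x$ would satisfy $X\leq1<X+sY$ and $Y\leq\tau_i\leq R_K$. This would produce a cut point before $s$. So no such index is lost, and Lemma \ref{L1} gives $T^ju_sx=p_{1+s\tau_j,s}T^jx$. By the third condition, this point lies in the cell of $T^jx$.
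\end{proof}

\section{The dyadic pieces of a spectral measure}\label{sec:6}

The spectral measure $\sigma_f$ of $f$ is defined by $\langle U^nf,f\rangle=\int_\TT e(n\theta)\,d\sigma_f$. Fix a smooth even function $\phi$ that equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$, and put
\[V_N(\theta)=\sum_n\phi(n/N)e(n\theta),\qquad\psi_N=V_{2N}-V_N.\]
We have the standard bounds
\begin{equation}\label{e61}
\|V_N\|_1\ll1,\qquad\|V_N\|_\infty+\|V_N'\|_1\ll N,\qquad\int_\TT|V_N(\theta)|\,\|\theta\|\,d\theta\ll1/N.
\end{equation}
Given $t$ and $N$, put $\delta=t/N^2$. Let $\nu_{x,R}$ be the distribution of $Z_x(R,s)$ for $s$ uniform in $[0,\delta]$, and write
\[\widehat\nu_{x,R}(\theta)=\frac1\delta\int_0^\delta e(\theta Z_x(R,s))\,ds.\]

\begin{proposition}\label{P2}
There are constants $t_*$ and $C_0\geq100$, with $C_0$ an integer, for which the following holds. Let $f$ be $N_*$-regular with spectral measure $\sigma$. Let $t\geq t_*$ and $N\geq\max(N_*,t^{C_0})$ be integers, and let $w$ be a trigonometric polynomial of degree at most $2t^4$ with $0\leq w\leq1$. Then
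\[\|(w\sigma)*\psi_N\|_1\ll t^{3/8}\,\mathcal I^{1/2}+t^{-1/10},\qquad\text{where}\quad\mathcal I=\sup_{\bt N\leq R\leq5\bt N}\int\!\!\int_\TT|\widehat\nu_{x,R}|^2w^2\,d\sigma\,d\mu(x).\]
\end{proposition}

The proof occupies the next three subsections. We assume that $N$ exceeds a large power of $t$. We call a quantity \textit{negligible} if it is $O(t^CN^{-c})$ for constants $C,c>0$ that do not depend on $C_0$. Put
\[L=2t^4,\qquad K=\lfloor Nt^{-3/4}\rfloor,\qquad f_w=\sum_{|d|\leq L}\widehat w(d)U^df.\]
Then $K\geq N^{99/100}$, $\|f_w\|_2\leq1$, $\|f_w\|_\infty\leq2L+1$, and the spectral measure of $f_w$ is $w^2\sigma$.

\subsection{Reduction to a conditional expectation}

The part $\psi_N^+$ of $\psi_N$ with positive frequencies has bounded $L^1$ norm, and $\psi_N=2\,\mathrm{Re}\,\psi_N^+$. By duality, it suffices to bound $\int\Phi w\,d\sigma$ for
\[\Phi(\theta)=\sum_{N<n<4N}a_ne(n\theta),\qquad\|\Phi\|_\infty\leq1.\]
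Since $U$ is unitary,
\begin{equation}\label{e62}
\int\Phi w\,d\sigma=\sum_na_n\langle U^nf_w,f\rangle=\frac1K\sum_{N\leq m<5N}\bigg\langle U^mf_w,\sum_{j=0}^{K-1}\overline{a_{m-j}}\,U^jf\bigg\rangle.
\end{equation}
By Parseval's identity, any functions $\varphi_j\in L^2(\mu)$ satisfy
\[\sum_m\bigg\|\sum_j\overline{a_{m-j}}\,\varphi_j\bigg\|_2^2\leq\sum_j\|\varphi_j\|_2^2.\]
We apply this with $\varphi_j=\cE U^jf$ and with $\varphi_j=U^jf-\cE U^jf$. Define a function with values in the Euclidean space $\mathbb C^{4N}$ by
\[\bF(x)=(4N)^{-1/2}\big(f_w(T^mx)\big)_{N\leq m<5N}.\]
As $\cE$ is self-adjoint, \eqref{e62} and the Cauchy--Schwarz inequality give
\begin{equation}\label{e63}
\bigg|\int\Phi w\,d\sigma\bigg|\ll t^{3/8}\Big(\|\cE\bF\|_2+\max_{0\leq j<K}\|U^jf-\cE U^jf\|_2\Big).
\end{equation}
The maximum is negligible by Lemma \ref{L6}, because $\lambda\leq N^{4/5}$ and $K^{9/10}\geq N^{0.89}$.

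\subsection{Passing to a short average}

Let $\cA\bF(x)=\delta^{-1}\int_0^\delta\bF(u_sx)\,ds$. Write $\bF=\bF_1+\bF_2$, where $\bF_1=\bF$ if $|\bF|\leq2$ and $\bF_1=0$ otherwise. Expanding $f_w$ and using \eqref{e32} with $W=4N$, we see that $|\bF|^2-\|f_w\|_2^2$ is negligible in $L^1$. Hence $\|\bF_2\|_2$ is negligible.

An atom of length $\omega$ and its translate by $s\leq\delta$ have a symmetric difference of length at most $2\min(\delta,\omega)$. Therefore
\[|\cE(\bF_1-\cA\bF_1)|\leq4\min(1,\delta/\omega).\]
We have $\delta K^2\asymp t^{-1/2}$. So Lemma \ref{L5}, summed over dyadic values of $u$, gives
\[\int\min(1,\delta/\omega)^2\,d\mu\ll t^{-1}\log t+K^{-2}.\]
Since $\cE$ and $\cA$ are contractions on $L^2$, up to a negligible term we have
\begin{equation}\label{e64}
\|\cE\bF\|_2\ll\|\cA\bF\|_2+t^{-1/2}(\log t)^{1/2}.
\end{equation}

\subsection{The short average and the lost returns}

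Put $W=\lceil N^{1/2}\rceil$ and $D_*=\lfloor N^{\kappa/8}\rfloor$, so that $L\leq D_*$ and $3D_*\leq W^\kappa$. Put also $\epsilon=7\bt\delta N\asymp t/N$. Fix $m_0\in[N,5N]$, let $R=\bt m_0$, and consider the block $m_0\leq m<m_0+W$. Let $\mathcal J$ be the set of indices $1\leq j\leq6N$ that are lost for $u_\delta$. Let $\mathcal G$ be the set of $x$ satisfying the following conditions:
\begin{enumerate}
\item $\tau_{6N}\leq7\bt N$ and $|\tau_{m_0}-R|\leq m_0^{1-c_1}$;
\item $\#\mathcal J\leq D_*$, and $\mathcal J$ does not meet $[m_0-W,m_0+2W]$;
\item $\Lambda_x$ has no point with $1-\epsilon\leq X\leq1$ and $|Y-R|\leq10N^{1-c_1}$.
\end{enumerate}
The complement of $\mathcal G$ has negligible measure. For (1), this is Lemma \ref{L2}. Under (1), an index $j\in\mathcal J$ satisfies $\beta_j<1+\epsilon$, which has probability $\ll t/N$. So (2) fails with probability $\ll t/D_*+tW/N$. By \eqref{e21}, condition (3) fails with probability $\ll tN^{-c_1}$.

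Let $x\in\mathcal G$ and $0\leq s\leq\delta$, and let $D(s)$ be the number of indices $j\leq m_0$ lost for $u_s$. This is the number of points of $\Lambda_x$ with $0<X\leq1<X+sY$ and $0<Y/X\leq\tau_{m_0}$. All the points counted by $D(s)$ or by $Z_x(R,s)$ have $X\geq1-\epsilon$ and $Y/X=Y+O(t)$. So by (1) and (3),
\begin{equation}\label{e65}
D(s)=Z_x(R,s).
\end{equation}

By (2), for $m$ in the block and $|d|\leq L$, the $(m+d)$th index that is not lost is $m+d+D(s)$. Suppose that $T^jx\notin\mathcal B_\epsilon$ for $m-L\leq j\leq m+L+D_*$. By \eqref{e23}, this excludes a set of measure $\ll D_*(\lambda t/N)^{1/2}$, which is negligible. Lemma \ref{L1} then gives $f(T^{m+d}u_sx)=f(T^{m+d+D(s)}x)$. Hence, for each $m$ in the block and outside a set of negligible measure,
\begin{equation}\label{e66}
\cA U^mf_w(x)=\frac1\delta\int_0^\delta f_w(T^{m+D(s)}x)\,ds.
\end{equation}

For fixed integers $0\leq D,D'\leq D_*$, \eqref{e32} shows that
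\[\frac1W\sum_{m=m_0}^{m_0+W-1}f_w(T^{m+D}x)\overline{f_w(T^{m+D'}x)}-\int_\TT e((D-D')\theta)\,w^2\,d\sigma\]
has $L^1$ norm at most $(2L+1)^2W^{-\kappa}$. The sum of these bounds over all $D$ and $D'$ is still negligible. So we may substitute $D=D(s)$ and $D'=D(s')$, although they depend on $x$. Taking the squared modulus of \eqref{e66}, averaging over the block, and using \eqref{e65}, we obtain
\[\frac1W\sum_{m=m_0}^{m_0+W-1}\|\cA U^mf_w\|_2^2\leq\int\!\!\int_\TT|\widehat\nu_{x,R}|^2w^2\,d\sigma\,d\mu(x)\]
up to a negligible term. We cover $[N,5N)$ by $O(N/W)$ blocks and conclude that $\|\cA\bF\|_2^2\ll\mathcal I$, again up to a negligible term. Now choose $C_0$ so large that the negligible terms contribute $O(1/t)$ to \eqref{e63}. Then \eqref{e63} and \eqref{e64} prove Proposition \ref{P2}.

\subsection{Two bounds for $\mathcal I$}

\begin{proposition}\label{P3}
\begin{enumerate}
\item[(a)] If $f$ is a step function and $w(\theta)=\sin^{30}(\pi\theta)$, then $\|(w\sigma_f)*\psi_N\|_1\to0$ as $N\to\infty$.
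\item[(b)] Under the hypotheses of Proposition \ref{P2}, suppose that $w\sigma$ gives mass at most $2t^{-9/10}$ to every arc of length $1/t$. Then $\|(w\sigma)*\psi_N\|_1\ll t^{-1/40}$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $s>s'$, we have $Z_x(R,s)-Z_x(R,s')=Z_{u_{s'}x}(R,s-s')$. Since $u_{s'}$ preserves $\mu$, this difference has the same distribution as $Z_x(R,s-s')$. The corresponding triangle has area $A=|s-s'|R^2/2\asymp t|s-s'|/\delta$, and
\begin{equation}\label{e67}
\frac1{\delta^2}\int_0^\delta\!\!\int_0^\delta\min(1,A^{-9/10})\,ds\,ds'\ll t^{-9/10}.
\end{equation}

For (a), fix $t$ and note that $w(\theta)^2\exp(-c\|\theta\|^2A^{1/30})\ll A^{-1}$. We expand $|\widehat\nu_{x,R}|^2$ as a double integral in $s$ and $s'$. Proposition \ref{P1} and \eqref{e67} then give $\limsup_N\mathcal I\ll t^{-9/10}$. By Proposition \ref{P2}, the upper limit in (a) is $\ll t^{-3/40}$, and $t$ is arbitrarily large.

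For (b), Lemma \ref{L3} shows that $\nu_{x,R}$ is supported in $[0,25\bt^2t]$ for all $x$ outside a set of measure $\ll t^{-9/10}$. We use Gallagher's form of the large sieve \cite{Ga}. On an arc $J$ of length $1/t$, a trigonometric polynomial $\Psi$ satisfies $\sup_J|\Psi|^2\leq\int_J(t|\Psi|^2+2|\Psi\Psi'|)$. Summing over the arcs and using Parseval's identity, we get for these $x$
\[\int_\TT|\widehat\nu_{x,R}|^2w^2\,d\sigma\ll t^{1/10}\sum_D\nu_{x,R}(D)^2.\]
The sum on the right is the probability that $Z_x(R,s)=Z_x(R,s')$. By Lemma \ref{L3} and \eqref{e67}, its integral in $x$ is $\ll t^{-9/10}$. Thus $\mathcal I\ll t^{-4/5}$, and $\frac38-\frac25=-\frac1{40}$.
\end{proof}

\section{Absolute continuity of the spectrum}\label{sec:7}

We identify integrable functions on $\TT$ with measures, and we write $\|\cdot\|$ for the total variation of a measure. For a positive measure $\rho$ of mass at most $1$, define
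\[\mathcal H_t(\rho)=\{\theta:\rho([\theta-2/t,\theta+2/t])>t^{-9/10}\},\qquad b_t(\rho)=\rho(\mathcal H_t(\rho)).\]
Let $\mathcal H_t^*(\rho)$ be the $1/t$-neighborhood of $\mathcal H_t(\rho)$. At most $t^{9/10}$ of the arcs occurring in the definition can be disjoint, so
\begin{equation}\label{e71}
|\mathcal H_t^*(\rho)|\ll t^{-1/10}.
\end{equation}
We integrate the $t$-Lipschitz function $\max(0,1-t\,\mathrm{dist}(\theta,\mathcal H_t(\rho)))$ against $\rho$ and use \eqref{e61}. This gives
\begin{equation}\label{e72}
b_t(\rho)\leq\int_{\mathcal H_t^*(\rho)}|\rho*V_N|\,d\theta+O(t/N).
\end{equation}

We first show that the part of a spectral measure that is spread out at one scale is close to a smooth density. We then show that almost all of the measure is spread out at every large scale.

\begin{proposition}\label{P4}
Let $f$ be $N_*$-regular with spectral measure $\sigma$. Let $t$ be a power of $2$ that exceeds a suitable constant and satisfies $t^{C_0}\geq N_*$. Then
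\[\|\sigma-\sigma*V_{t^{C_0}}\|\ll b_t(\sigma)+t^{-1/50}.\]
\end{proposition}

\begin{proof}
Put $t_0=t$, $t_{i+1}=t_i^{20C_0}$, $N_i=t_i^{C_0}$, and $\sigma_0=\sigma$. Given $\sigma_i$, let
\[\varphi_i(\theta)=\max\big(0,1-t_i\,\mathrm{dist}(\theta,\TT\setminus\mathcal H_{t_i}(\sigma_i))\big).\]
Let $w_i$ be the convolution of $\varphi_i$ with the Fej\'er kernel of degree $t_i^4$, and put $\sigma_{i+1}=w_i\sigma_i$. Then $0\leq w_i\leq1$ and $|w_i-\varphi_i|\ll t_i^{-2}$. Hence
\begin{equation}\label{e73}
\|\sigma_i-\sigma_{i+1}\|\ll b_{t_i}(\sigma_i)+t_i^{-2}.
\end{equation}
An arc of length $1/t_i$ on which $\varphi_i$ is not identically zero has $\sigma_i$-measure at most $t_i^{-9/10}$. So $\sigma_{i+1}$ gives mass at most $2t_i^{-9/10}$ to every arc of that length. Also $\sigma_{i+1}=w\sigma$, where $w=w_0\cdots w_i$ has degree at most $2t_i^4$. We apply Proposition \ref{P3}(b) to the $O(\log t_i)$ powers of $2$ between $N_i$ and $N_{i+1}$, obtaining
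\begin{equation}\label{e74}
\|\sigma_{i+1}*V_{N_{i+1}}-\sigma_{i+1}*V_{N_i}\|_1\ll t_i^{-1/50}.
\end{equation}
Since $|\sigma_{i+1}*V_{N_i}|\ll N_i$, it follows from \eqref{e71}, \eqref{e72}, and \eqref{e74} that
\[b_{t_{i+1}}(\sigma_{i+1})\ll N_it_{i+1}^{-1/10}+t_i^{-1/50}+t_{i+1}/N_{i+1}\ll t_i^{-1/50}.\]

By \eqref{e73}, the measures $\sigma_i$ therefore converge in total variation to a measure $\sigma_\infty$ with $\|\sigma-\sigma_\infty\|\ll b_t(\sigma)+t^{-1/50}$. By \eqref{e73} and \eqref{e74}, the functions $\rho_i=\sigma_{i+1}*V_{N_i}$ satisfy $\|\rho_{i+1}-\rho_i\|_1\ll t_i^{-1/50}$. So they converge in $L^1$, and comparing Fourier coefficients shows that their limit is $\sigma_\infty$. Thus $\|\sigma_\infty-\rho_0\|\ll t^{-1/50}$. Finally, $\|\rho_0-\sigma*V_{N_0}\|_1\ll\|\sigma_1-\sigma\|$, which is bounded by \eqref{e73}.
\end{proof}

\begin{lemma}\label{L7}
If $f$ is a step function with integral zero, then $b_{2^k}(\sigma_f)\to0$ as $k\to\infty$.
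\end{lemma}

\begin{proof}
Let $\rho=\sin^{30}(\pi\theta)\,\sigma_f$ and $m_k(\theta)=2^k\rho([\theta,\theta+2^{-k}))$. Then $m_k$ is the average of $m_{k+1}$ and its translate by $2^{-k-1}$. The difference of these two functions is $\rho*\vartheta_k$, where $\vartheta_k$ has integral zero, $L^1$ norm $2$, variation $O(2^k)$, and support of length $2^{-k}$. By \eqref{e61}, for $1\leq r\leq k$,
\[\|\vartheta_k*V_{2^{k-r}}\|_1+\|\vartheta_k-\vartheta_k*V_{2^{k+r}}\|_1\ll2^{-r}.\]
For fixed $r$, Proposition \ref{P3}(a) gives $\|\rho*(V_{2^{k+r}}-V_{2^{k-r}})\|_1\to0$. Hence $\|\rho*\vartheta_k\|_1\to0$.

For $a,b\geq0$, we have
\[\frac{a\log a+b\log b}2-\frac{a+b}2\log\frac{a+b}2\leq\frac{|a-b|}2.\]
So $\int m_{k+1}\log m_{k+1}\leq\int m_k\log m_k+\|\rho*\vartheta_k\|_1$, and therefore $\int m_k\log^+m_k=o(k)$. Put $t=2^k$. Separating the set where $m_k\leq t^{1/20}$ and using \eqref{e71}, we get
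\[\rho(\mathcal H_t(\sigma_f))\leq\int_{\mathcal H_t^*(\sigma_f)}m_k\,d\theta\ll t^{-1/20}+\frac1k\int m_k\log^+m_k\,d\theta\to0.\]
Outside any neighborhood of $0$, the measure $\sigma_f$ is bounded by a multiple of $\rho$. Since $T$ is ergodic, $\sigma_f(\{0\})=0$, and the lemma follows.
\end{proof}

\begin{corollary}\label{C3}
The spectral measure of every function in $L^2_0(\mu)$ is absolutely continuous.
\end{corollary}

\begin{proof}
Let $f$ be a step function with integral zero. By Proposition \ref{P4} and Lemma \ref{L7}, $\sigma_f$ is a limit in total variation of absolutely continuous measures. Such functions span a dense subspace of $L^2_0(\mu)$, and the absolutely continuous subspace of $U$ is closed.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{sec:8}

It remains to show that the spectral multiplicity is infinite at almost every $\theta$. As in \cite{FFK}, we do this by finding many functions whose cyclic subspaces are almost orthogonal. Our functions take independent random values on the cells. Let $\mathcal G_\lambda$ be the set of $x$ such that $T^nx$ is not in the cell of $x$ for any $1\leq n\leq4\lambda^{5/4}$.

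\begin{lemma}\label{L8}
We have $1-\mu(\mathcal G_\lambda)\ll\lambda^{-1/100}$.
\end{lemma}

\begin{proof}
By Markov's inequality, we may discard the $x$ for which $\beta>\lambda^{1/100}$ or $\tau_n>\lambda^{63/50}$ for some $n\leq4\lambda^{5/4}$. Suppose that $T^nx$, with coordinates $\alpha'$ and $\beta'$, lies in the cell of $x$. Then $h_{\tau_n}P(\alpha,\beta)\gamma=P(\alpha',\beta')$ for some $\gamma\in\Gamma$ with columns $v$ and $v'$. Put $\ell=\ell_\alpha(v)$. We have
\[\ell=\beta/\beta',\qquad\ell_\alpha(v')=\alpha'\ell,\qquad1\leq v_2\leq\lambda^{63/50},\qquad|\ell-1|\leq\beta/\lambda\leq\lambda^{-99/100}.\]
The relation $\det\gamma=1$ gives $v_2'=1/\ell+v_2\alpha'$, and so
\[\operatorname{tr}\gamma=\ell+1/\ell+v_2(\alpha'-\alpha).\]
Given $v_2$, the trace thus takes $O(1+v_2/\lambda)$ values. For each of them, $v_1$ solves the congruence $v_1(\operatorname{tr}\gamma-v_1)\equiv1\bmod{v_2}$. A monic quadratic congruence has $O_\epsilon(v_2^{1/2+\epsilon})$ solutions, and $|v_1|\leq v_2+2$. Each $v$ confines $\alpha$ to an interval of length $2\lambda^{-99/100}/v_2$. The total measure is therefore
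\[\ll_\epsilon\lambda^{-99/100}\sum_{v_2\leq\lambda^{63/50}}(1+v_2/\lambda)\,v_2^{-1/2+\epsilon}\ll_\epsilon\lambda^{-1/10+2\epsilon}.\qedhere\]
\end{proof}

\begin{proposition}\label{P5}
Let $\xi$ be a complex random variable with $|\xi|\leq1$, $\mathbb E\xi=0$, and $\mathbb E|\xi|^2=\varsigma$. Let $t$ be a power of $2$, and put $N_*=t^{C_0}$ and $\lambda=\lfloor N_*^{4/5}\rfloor$. Let $f$ be the $\lambda$-step function whose values $\xi_C$ on the cells $C$ are independent copies of $\xi$. Then $\|\sigma_f-\varsigma\,d\theta\|\to0$ in probability as $t\to\infty$.
\end{proposition}

\begin{proof}
Let $f'=f\mathbf 1_{\mathcal G_\lambda}$. On an orbit segment of length at most $4\lambda^{5/4}$, the points that belong to $\mathcal G_\lambda$ lie in distinct cells. So for fixed $x$, the variables $f'(T^nx)$ along such a segment are independent and have mean zero.

We first show that $f$ is $N_*$-regular with probability tending to $1$. For $W\geq\lambda^{4/c_1}$, condition \eqref{e32} follows from Lemma \ref{L2} once $\lambda$ is large. For $N_*^{1/2}\leq W\leq\lambda^{4/c_1}$, we have $W^\kappa\leq\lambda^{1/500}$. Let $W_0=\lceil\lambda^{1/2}\rceil$ and $|d|\leq\lambda^{1/500}$. For fixed $x$, the variable
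\[\frac1{W_0}\sum_{n<W_0}f'(T^{n+d}x)\overline{f'(T^nx)}\]
has variance $O(1/W_0)$. Its mean is $0$ if $d\neq0$, and is $\varsigma W_0^{-1}\sum_{n<W_0}\mathbf 1_{\mathcal G_\lambda}(T^nx)$ if $d=0$. With Lemma \ref{L8}, this gives $\mathbb E\,\Err_f(W_0,d)\ll\lambda^{-1/100}$. By Markov's inequality, with probability tending to $1$ we have $\Err_f(W_0,d)\leq\lambda^{-1/400}$ for all these $d$. Splitting a sum of length $W$ into blocks of length $W_0$ then yields
\[\Err_f(W,d)\leq\lambda^{-1/400}+O(W_0/W)\leq\lambda^{-1/500}\leq W^{-\kappa},\]
as required.

Next, we estimate $\sigma_f*V_{N_*}$. For $1\leq n\leq2N_*$, the definition of $\mathcal G_\lambda$ gives
\[\langle U^nf',f'\rangle=\sum_{C\neq C'}m_{C,C'}\,\xi_{C'}\overline{\xi_C},\qquad m_{C,C'}=\mu\big(C\cap\mathcal G_\lambda\cap T^{-n}(C'\cap\mathcal G_\lambda)\big).\]
Hence $\mathbb E|\langle U^nf',f'\rangle|^2\leq2\sum m_{C,C'}^2\ll\lambda^{-2}$. Similarly, $\|f'\|_2^2$ has mean $\varsigma\mu(\mathcal G_\lambda)$ and variance $O(\lambda^{-2})$. By Parseval's identity,
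\[\mathbb E\,\|\sigma_{f'}*V_{N_*}-\varsigma\|_2^2\ll N_*\lambda^{-2}+\lambda^{-1/50}\to0.\]
Since $\|\sigma_f-\sigma_{f'}\|\leq2\|f-f'\|_2\to0$, we conclude that $\|\sigma_f*V_{N_*}-\varsigma\|_1\to0$ in probability. By \eqref{e71} and \eqref{e72}, we also have $b_t(\sigma_f)\to0$ in probability. Proposition \ref{P4} now completes the proof.
\end{proof}

To finish, fix $n\geq1$. Let $f_1,\ldots,f_n$ be independent random functions as in Proposition \ref{P5}, with $\xi$ uniform on the unit circle. The proposition applies to each $f_j$ with $\varsigma=1$. It also applies to $(f_j+i^lf_k)/2$, for $j\neq k$ and $0\leq l\leq3$, with $\varsigma=\frac12$. By polarization, we can choose $t$ and values of $f_1,\ldots,f_n$ for which the matrix of cross-spectral measures $(\sigma_{f_j,f_k})$ is arbitrarily close in total variation to the identity matrix times $d\theta$. Subtracting from each $f_j$ its integral only removes the atoms at $0$.

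The matrix of densities is therefore invertible outside a set of $\theta$ of arbitrarily small Lebesgue measure. By the spectral theorem, its rank is almost everywhere at most the multiplicity of $U$ on $L^2_0(\mu)$. So the multiplicity is at least $n$ almost everywhere, for every $n$. Together with Corollary \ref{C3} and the separability of $L^2(\mu)$, this proves Theorem \ref{T1}.

\begin{remark}
The invariance of $M$ under $\Gamma(n_0)$ enters only through Section \ref{sec:4}, where it lets us describe $\mathcal V_g$ by congruences. We do not treat sets $M$ that are invariant under no $\Gamma(n)$. The rest of the argument would apply to them if Lemma \ref{L3} and Proposition \ref{P1} were proved in that case.
\end{remark}

\end{document}
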